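\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\newtheorem{priorTheorem}{Theorem}
\renewcommand{\thepriorTheorem}{\Alph{priorTheorem}}
\numberwithin{equation}{section}

\def\ZE{\mathbb E}
\def\ZP{\mathbb P}
\def\ZR{\mathbb R}
\def\ZI{\mathbf 1}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cJ{\mathcal J}
\def\cQ{\mathcal Q}
\def\cR{\mathcal R}
\def\cS{\mathcal S}

\title[Discrepancy and the small ball inequality]{On the discrepancy function and the small ball inequality in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
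\begin{abstract}
We prove that every set of $N$ points in the three-dimensional unit cube has star discrepancy at least $c(\log N)^{3/2}$ and $L^1$-discrepancy at least $c\log N$. We also prove the signed small ball conjecture in dimension three and find the exact logarithmic order of the small ball probability of the three-parameter Brownian sheet.
\end{abstract}

\maketitle

\section{Introduction}

We begin with two classical results. For a set $P\subset[0,1)^d$ of $N\ge2$ points let
\[
D_P(x)=\#\big(P\cap[0,x_1)\times\dots\times[0,x_d)\big)-Nx_1\cdots x_d
\]
be its discrepancy function. For a dyadic interval $I$ let $h_I$ equal $1$ on the left half of $I$, $-1$ on the right half and $0$ elsewhere. For a dyadic box $R$ let $h_R$ be the tensor product of these functions.

\begin{priorTheorem}[Roth \cite{Roth1}, Schmidt \cite{Sch}, Hal\'asz \cite{Hal}]
In every dimension $\|D_P\|_2\ge c_d(\log N)^{(d-1)/2}$. If $d=2$, then also $\|D_P\|_\infty\ge c\log N$ and $\|D_P\|_1\ge c\sqrt{\log N}$.
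\end{priorTheorem}

\begin{priorTheorem}[Talagrand \cite{Tal}, see also \cite{Tem}]
If $d=2$, then for all real coefficients
\[
\Big\|\sum_{|R|=2^{-n}}\alpha_Rh_R\Big\|_\infty\ge c\,2^{-n}\sum_{|R|=2^{-n}}|\alpha_R|.
\]
\end{priorTheorem}

The conjectured extensions to $d\ge3$ (see \cite{BLV}, \cite{BL2}, \cite{ABL}) are
\begin{equation}\label{conjD}
\|D_P\|_\infty\ge c_d(\log N)^{d/2},\qquad \|D_P\|_1\ge c_d(\log N)^{(d-1)/2},
\end{equation}
and the small ball inequality
\begin{equation}\label{conjS}
n^{(d-2)/2}\Big\|\sum_{|R|=2^{-n}}\alpha_Rh_R\Big\|_\infty\ge c_d\,2^{-n}\sum_{|R|=2^{-n}}|\alpha_R|.
\end{equation}
The case $\alpha_R=\pm1$ of \eqref{conjS} is called the signed small ball conjecture. It asserts that the norm on the left is at least $c_dn^{d/2}$, whereas orthogonality gives only $c_dn^{(d-1)/2}$.

The best bounds known to us for $d=3$ are the following. Beck \cite{Beck} improved Roth's bound for $\|D_P\|_\infty$ by a power of $\log\log N$. Bilyk and Lacey \cite{BL1} obtained $(\log N)^{1+\eta}$ for some $\eta>0$, and Puchhammer \cite{Puc} showed that one can take $\eta=0.017$. For signed sums Bilyk, Lacey, Parissis and Vagharshakyan \cite{BLPV} obtained the lower bound $n^{9/8}$. For $\|D_P\|_1$ the best bound is Hal\'asz's $\sqrt{\log N}$.

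In this paper we prove both inequalities \eqref{conjD} and the signed small ball conjecture for $d=3$. They follow from two theorems whose hypotheses are purely local.

We need some notation. We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$, and $a\sim b$ if $a\lesssim b\lesssim a$. The first and the last quarter of a dyadic interval $I$ are denoted by $I^-$ and $I^+$. Mixed differences of functions of two and three variables are
\begin{align*}
\square f&=f(y,z)-f(y,z')-f(y',z)+f(y',z'),\\
\square G&=\square\big(G(x,\cdot,\cdot)-G(x',\cdot,\cdot)\big).
\end{align*}

\begin{definition}
Let $A\ge1$ and let $G$ be a bounded real Borel function on $[0,1)^3$. A dyadic box $R=I\times J\times K$ is called $A$-regular for $G$ if
\begin{enumerate}
\item[(R1)] there is a sign $\epsilon_R$ such that $\epsilon_R\,\square G\ge1$ whenever $(x,y,z)\in I^+\times J^+\times K^+$ and $(x',y',z')\in I^-\times J^-\times K^-$;
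\item[(R2)] for every integer $s\ge0$ we have $|\square G|\le A2^{-s/4}$ whenever $y,y'\in J$, $z,z'\in K$, and $x,x'$ lie in one dyadic subinterval of $I$ of length $2^{-s}|I|$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T1}
Let $n\ge1$ and let $\cR$ be a family of boxes of volume $2^{-n}$ that are $A$-regular for $G$. Then
\[
\|G\|_\infty\ge c(A)\,n^{-1/2}\,2^{-n}\,\#\cR,
\]
where $c(A)>0$ depends only on $A$.
\end{theorem}

\begin{theorem}\label{T2}
Under the same hypotheses $\|G\|_1\gtrsim (An)^{-1}\,2^{-n}\,\#\cR$.
\end{theorem}

There are about $n^22^n$ dyadic boxes of volume $2^{-n}$. If a fixed proportion of them are regular, the two lower bounds are $n^{3/2}$ and $n$.

\begin{corollary}\label{C1}
Every set $P\subset[0,1)^3$ of $N\ge2$ points satisfies
\[
\|D_P\|_\infty\gtrsim(\log N)^{3/2},\qquad \|D_P\|_1\gtrsim\log N.
\]
\end{corollary}

The second bound is optimal, since Roth \cite{Roth2} constructed sets with $\|D_P\|_2\lesssim\log N$. We do not claim that the first is optimal: the best known sets have $\|D_P\|_\infty\lesssim\log^2N$.

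\begin{corollary}\label{C2}
Let $d=3$, $n\ge2$, and $H=\sum_{|R|\ge2^{-n}}\alpha_Rh_R$ with real coefficients. Then for all $t>0$
\begin{equation}\label{weak}
t\,2^{-n}\,\#\{R:\ |R|=2^{-n},\ |\alpha_R|\ge t\}\lesssim\sqrt n\,\|H\|_\infty.
\end{equation}
In particular, \eqref{conjS} holds for coefficients in $\{0,\pm1\}$, and for any choice of signs
\begin{equation}\label{signed}
\Big\|\sum_{|R|=2^{-n}}\pm h_R\Big\|_\infty\gtrsim n^{3/2}.
\end{equation}
For arbitrary coefficients $2^{-n}\sum_{|R|=2^{-n}}|\alpha_R|\lesssim\sqrt n\,\log n\,\|H\|_\infty$.
\end{corollary}

Random signs show that \eqref{signed} is sharp, by Hoeffding's inequality and a union bound over $2^{3n+3}$ cubes. For arbitrary coefficients our bound falls short of \eqref{conjS} by the factor $\log n$.

\begin{corollary}\label{C3}
The Brownian sheet $B$ on $[0,1]^3$ satisfies
\[
-\ln\ZP(\|B\|_\infty\le\varepsilon)\sim\varepsilon^{-2}\log^5(1/\varepsilon),\qquad 0<\varepsilon<1/2.
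\]
\end{corollary}

The upper bound here is a theorem of Dunker, K\"uhn, Lifshits and Linde \cite{DKLL}. We prove the lower bound, previously known with an exponent slightly larger than $4$ in place of $5$ (see \cite{BLV}). The two-parameter case is due to Talagrand \cite{Tal}.

Our argument has some resemblance to that of Karagulyan \cite{Kar}. There sums of non-overlapping Haar polynomials are controlled by one square function outside an exceptional set. By the Chang--Wilson--Wolff inequality \cite{CWW} this set is exponentially small, so it survives a union bound. In our setting the inequality is reversed. Slicing a three-dimensional Haar sum in the first variable gives non-overlapping double Haar polynomials. We show that their square function is \emph{large} outside a set of measure $e^{-cn}$, and this set survives a change of measure by a Riesz product with up to $n$ factors. The inequality of \cite{CWW} does not give such a lower bound, and Proposition \ref{P1} takes its place.

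\begin{remark}
Riesz products were introduced in these problems by Hal\'asz \cite{Hal} and Temlyakov \cite{Tem}. The reduction of the signed inequality to a lower bound for a square function off a small set appears in \cite{BLPV}. The minimization in Proposition \ref{P1} is Csisz\'ar's $I$-projection \cite{Csi}. The use of $2\times2$ minors of $e^{if}$ in Lemma \ref{L1} is close in spirit to the characteristic function estimates for Markov chains in \cite{DS}.
\end{remark}

\begin{question}
Can the factor $\log n$ in Corollary \ref{C2} be removed? Does Proposition \ref{P1} have an analogue in three or more variables? Our proof does not reach $d\ge4$.
\end{question}

\section{An entropy inequality}

Fix $n\ge1$ and $A\ge1$, and put
\[
\theta=\frac1{A\sqrt n},\qquad \gamma=\frac{\theta}{50},\qquad \psi(s)=|s|-\ln(1+|s|).
\]
We shall use the elementary relations
\begin{gather}
0\le\psi(s)\le\min(s^2,|s|),\qquad |e^{is}-1|^2\lesssim1-e^{-\psi(s)},\label{psi}\\
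\int_\ZR e^{-|u|}e^{-|u+s|}\,du=e^{-\psi(s)}.\label{conv}
\end{gather}
In this section all given functions on $[0,1)^2$ are real and constant on the dyadic squares of side $2^{-n-2}$. A \emph{density} is such a function that is nonnegative and has integral $1$.

A dyadic rectangle $Q=J\times K$ is called \emph{active} for $f$ if, for some sign $\epsilon_Q$,
\[
\theta\le\epsilon_Q\,\square f\le A\theta\quad\text{for all } y\in J^+,\ y'\in J^-,\ z\in K^+,\ z'\in K^-.
\]
We say that a condition on mixed differences holds \emph{on $Q$} if it holds for all $y,y'\in J$ and $z,z'\in K$.

The following lemma says that a function with many active rectangles cannot concentrate near zero, even after other functions have been forced to be small.

\begin{lemma}\label{L1}
Let $0\le m\le n$, let $\cQ$ be a family of rectangles of area $2^{-m}$ that are active for $f$, and put $\Lambda=\sum_{Q\in\cQ}\ZI_Q$. Let $r\ge0$ and suppose that the functions $L,g_1,\dots,g_r$ satisfy
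\begin{equation}\label{low}
\square L=0,\qquad \sum_{t=1}^r|\square g_t|\le\gamma\qquad\text{on every }Q\in\cQ.
\end{equation}
If $v=\exp\big(L-\sum_t\psi(g_t)\big)$ is a density, then
\[
\int\Lambda v\lesssim A^2n\int|e^{if}-1|^2v+\int Lv.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. An auxiliary variable.}
Put $g=(g_1,\dots,g_r)$ and $\kappa(u)=e^{-|u|_1}$ for $u\in\ZR^r$, where $|\cdot|_1$ is the $\ell^1$-norm. If $r=0$, the variable $u$ is absent. Let $\ZP$ be the measure on $[0,1)^2\times\ZR^r$ given by the function
\[
\rho(y,z,u)=e^{L(y,z)}\kappa(u)\kappa(\tilde u),\qquad \tilde u=u+g(y,z).
\]
By \eqref{conv}, $\ZP$ is a probability measure, and $(y,z)$ has density $v$.

Both $\kappa(u)^2\,dy\,dz\,du$ and $\kappa(\tilde u)^2\,dy\,dz\,du$ are probability measures. The relative entropies of $\ZP$ with respect to them,
\[
H_1=\ZE\ln\frac{\rho}{\kappa(u)^2},\qquad H_2=\ZE\ln\frac{\rho}{\kappa(\tilde u)^2},
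\]
are therefore nonnegative, and $H_1+H_2=2\int Lv$.

Let $\cF_k$ be generated by $z$, $u$ and the first $k$ binary digits of $y$. Let $\cG_l$ be generated by $y$, $\tilde u$ and the first $l$ binary digits of $z$. Consider the dyadic interval of length $2^{-k}$ containing $y$, and let $X_k$ be the event that one of its quarters has conditional probability less than $1/8$ given $\cF_k$. Define $Y_l$ in the same way for $z$ and $\cG_l$.

Under the first reference measure the digits of $y$ are fair, independent, and independent of $(z,u)$. By the chain rule, the expected relative entropies of the conditional law of digit $k+1$ given $\cF_k$ sum to at most $H_1$. For the pairs of digits $k+1,k+2$ the sum is at most $2H_1$. On $X_k$ the relative entropy of this pair is at least $1/32$, by Pinsker's inequality. The same reasoning applies to $z$ with the second reference measure. Hence
\begin{equation}\label{bad}
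\sum_{k=0}^n\ZP(X_k)+\sum_{l=0}^n\ZP(Y_l)\le64(H_1+H_2)=128\int Lv.
\end{equation}
Finally, put $F=e^{if}$ and $M_k=\ZE(F\,|\,\cF_k)$. Orthogonality of martingale differences gives
\begin{equation}\label{bessel}
\sum_{k=0}^n\ZE|M_{k+2}-M_k|^2\le2\,\ZE|F-1|^2.
\end{equation}

\emph{Step 2. Approximate independence.}
Fix $Q=J\times K\in\cQ$ with $|J|=2^{-k}$ and $|K|=2^{-l}$, and fix $(y_0,z_0)\in Q$. Put $g_K(z)=g(y_0,z)$ and $g_J(y)=g(y,z_0)-g(y_0,z_0)$. By \eqref{low}, on $Q$ we have
\[
L=L_J(y)+L_K(z),\qquad g=g_J(y)+g_K(z)+\tau(y,z),\qquad|\tau|_1\le\gamma.
\]
On $Q\times\ZR^r$ replace $u$ by $U=u+g_K(z)$. This change of variables preserves Lebesgue measure, and
\begin{equation}\label{factor}
\rho=e^{L_J(y)}\kappa\big(U+g_J(y)+\tau(y,z)\big)\cdot e^{L_K(z)}\kappa\big(U-g_K(z)\big).
\end{equation}
For fixed $U$ let $\mu$ and $\nu$ be the probability measures on $J$ and $K$ proportional to $e^{L_J}\kappa(U+g_J)\,dy$ and $e^{L_K}\kappa(U-g_K)\,dz$. Let $\ZP_{Q,U}$ and $\ZE_{Q,U}$ denote conditioning on $(y,z)\in Q$ and on the value of $U$.

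The function $\ln\kappa$ is $1$-Lipschitz for $|\cdot|_1$. So at every point of $Q\times\ZR^r$ the following hold.
\begin{enumerate}
\item[(a)] The law of $(y,z)$ under $\ZP_{Q,U}$ equals $\mu\times\nu$ up to a factor in $[e^{-2\gamma},e^{2\gamma}]$.
\item[(b)] The law of $y$ given $\cF_k$ equals $\mu$ up to a factor in $[e^{-2\gamma},e^{2\gamma}]$. The same is true given $\cF_{k+2}$, with $\mu$ conditioned on the quarter of $J$ containing $y$.
\item[(c)] The law of $z$ given $\cG_l$ equals $\nu$ up to a factor in $[e^{-4\gamma},e^{4\gamma}]$.
\end{enumerate}
Statements (a) and (b) follow from \eqref{factor}, since fixing $(z,u)$ is the same as fixing $(z,U)$. For (c), the conditional law is proportional to $e^{L_K(\zeta)}\kappa(\tilde u-g(y,\zeta))\,d\zeta$ on $K$, and
\[
\tilde u-g(y,\zeta)=U-g_K(\zeta)+\tau(y,z)-\tau(y,\zeta).
\]

Call $U$ \emph{balanced} if the four numbers $\mu(J^\pm)$, $\nu(K^\pm)$ are at least $1/16$. Since $e^{4\gamma}<2$, (b) and (c) show that
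\begin{equation}\label{unbal}
\ZP_{Q,U}(X_k\cup Y_l)=1\quad\text{if $U$ is not balanced.}
\end{equation}

\emph{Step 3. A determinant.}
Let $U$ be balanced. Denote by $\mu^\pm$ and $\nu^\pm$ the measures $\mu$ and $\nu$ conditioned on $J^\pm$ and $K^\pm$. For $a,b\in\{+,-\}$ put
\[
F_a(z)=\int F(y,z)\,d\mu^a(y),\qquad F_{ab}=\int F_a\,d\nu^b,\qquad \Delta=F_{++}F_{--}-F_{+-}F_{-+}.
\]
We have $F(y,z)F(y',z')=F(y,z')F(y',z)e^{i\square f}$, so
\[
\Delta=\int F(y,z')F(y',z)\big(e^{i\square f}-1\big)\,d\mu^+(y)\,d\mu^-(y')\,d\nu^+(z)\,d\nu^-(z').
\]
Here $\square f$ has constant sign and $\theta\le|\square f|\le A\theta\le1$. If the two factors $F$ are replaced by $1$, the integral has imaginary part at least $\theta/2$ in modulus. The error of this replacement is at most $A\theta$ times the integral of $|F(y,z')-1|+|F(y',z)-1|$. By (a) and balance, $\mu^a\times\nu^b\le512\,\ZP_{Q,U}$. Thus
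\begin{equation}\label{detlow}
|\Delta|\ge\theta/2-CA\theta\,\ZE_{Q,U}|F-1|.
\end{equation}

On the other hand, $\Delta=(F_{++}-F_{-+})F_{--}-(F_{+-}-F_{--})F_{-+}$, and so
\[
|\Delta|\le\int|F_+-F_-|\,d(\nu^++\nu^-).
\]
For fixed $U$ and $z\in K$, the function $M_k$ takes one value $M(z)$ for $y\in J$, and $M_{k+2}$ takes one value $M_\pm(z)$ for $y\in J^\pm$. By (b), $|M_\pm-F_\pm|\le e^{2\gamma}-1\le3\gamma$. Hence
\[
|F_+-F_-|\le6\gamma+|M_+-M|+|M_--M|.
\]
Using (a) and balance again, we obtain
\begin{equation}\label{detup}
|\Delta|\le12\gamma+C\,\ZE_{Q,U}|M_{k+2}-M_k|.
\end{equation}

Since $12\gamma<\theta/4$, relations \eqref{unbal}, \eqref{detlow}, \eqref{detup} and the Cauchy--Schwarz inequality give, for every $U$,
\[
1\lesssim\ZE_{Q,U}\Big(\theta^{-2}|M_{k+2}-M_k|^2+A^2|F-1|^2+\ZI_{X_k}+\ZI_{Y_l}\Big).
\]
Integrate in $U$ and sum over $Q\in\cQ$. Rectangles with the same $k$ are disjoint and $l=m-k$, so
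\[
\int\Lambda v\lesssim\sum_{k=0}^m\Big(A^2n\,\ZE|M_{k+2}-M_k|^2+A^2\,\ZE|F-1|^2+\ZP(X_k)+\ZP(Y_{m-k})\Big).
\]
The lemma now follows from \eqref{bad} and \eqref{bessel}.
\end{proof}

\begin{proposition}\label{P1}
Let $0\le m_1<\dots<m_p\le n$. For $r=1,\dots,p$ let $\cQ_r$ be a family of rectangles of area $2^{-m_r}$ that are active for $f_r$, and put $\Lambda_r=\sum_{Q\in\cQ_r}\ZI_Q$. Suppose that
\begin{equation}\label{tri}
\sum_{t<r}|\square f_t|\le\gamma\qquad\text{on every }Q\in\cQ_r.
\end{equation}
Then, with an absolute constant $C_0$, every density $w$ satisfies
\begin{equation}\label{ent}
\sum_{r=1}^p\int\Lambda_rw\le C_0A^2n\Big(\int w\ln w+\sum_{r=1}^p\int\psi(f_r)w\Big).
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume $w>0$. For $0\le r\le p$ put
\[
\Phi_r(v)=\int v\ln v+\sum_{t\le r}\int\psi(f_t)v.
\]
Let $V_r$ be the set of densities $v$ with $\int\Lambda_tv=\int\Lambda_tw$ for all $t\le\min(r+1,p)$. This is a compact convex set in a finite-dimensional space, and it contains $w$. Let $v_r$ minimize $\Phi_r$ on $V_r$ and put $\Gamma_r=\Phi_r(v_r)$. Then $0\le\Gamma_r\le\Phi_p(w)$.

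The minimizer is strictly positive, because $w>0$ and $s\ln s$ has derivative $-\infty$ at $0$. By the Lagrange multiplier rule,
\[
v_r=\exp\Big(L_r-\sum_{t\le r}\psi(f_t)\Big),
\]
where $L_r$ is a linear combination of $1$ and the $\Lambda_t$ with $t\le\min(r+1,p)$. Consequently $\int L_rv=\int L_rv_r=\Gamma_r$ for all $v\in V_r$.

Let $1\le r\le p$. Since $v_r\in V_{r-1}$, Jensen's inequality and \eqref{psi} give
\begin{align*}
\Gamma_r-\Gamma_{r-1}&=\int v_r\ln\frac{v_r}{v_{r-1}}+\int\psi(f_r)v_r\ge-\ln\int e^{-\psi(f_r)}v_{r-1}\\
&\ge\int\big(1-e^{-\psi(f_r)}\big)v_{r-1}\gtrsim\int|e^{if_r}-1|^2v_{r-1}.
\end{align*}
If $Q'$ and $Q$ are dyadic rectangles with $|Q'|\ge|Q|$, then one side of $Q'$ is at least as long as the corresponding side of $Q$. So $\ZI_{Q'}$ depends on at most one variable on $Q$. It follows that $\square L_{r-1}=0$ on every $Q\in\cQ_r$. Lemma \ref{L1}, applied with $f=f_r$, $L=L_{r-1}$ and $g=(f_1,\dots,f_{r-1})$, yields
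\[
\int\Lambda_rw=\int\Lambda_rv_{r-1}\lesssim A^2n(\Gamma_r-\Gamma_{r-1})+\Gamma_{r-1}.
\]
Summing over $r$ and using $p\le n+1$, we get \eqref{ent}.
\end{proof}

\begin{remark}
Let $p_m=\sum_{|Q|=2^{-m}}\pm h_Q$, $0\le m\le n$, be double Haar polynomials with arbitrary signs, and let $E=\{\sum_mp_m^2\le cn^2\}$. Take $A=1$, the functions $\theta p_m/4$, and $w=\ZI_E/|E|$ in \eqref{ent}. For a small absolute $c>0$ this gives $|E|\le e^{-cn}$, the estimate mentioned in the introduction.
\end{remark}

\section{Proof of Theorem \ref{T1}}

Replace $G$ by its averages over the dyadic cubes of side $2^{-n-2}$. This increases neither $\|G\|_\infty$ nor $\|G\|_1$. It also preserves the regularity of the boxes in $\cR$. Indeed, the new mixed difference is the average of the old one, with each of the six points running independently over its dyadic interval of length $2^{-n-2}$, and it vanishes if $x$ and $x'$ lie in the same such interval.

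Choose an integer $b=b(A)\ge2$ with
\begin{equation}\label{b}
A\sum_{s\ge1}2^{-sb/4}\le1/50.
\end{equation}
After losing a factor $b$ in $\#\cR$, we may assume that the first side of each box in $\cR$ has length $2^{-j}$ with $j\in\cJ$, where $\cJ$ is the part of one residue class modulo $b$ lying in $[0,n]$. Put
\[
\Lambda=\sum_{R\in\cR}\ZI_R,\qquad \lambda=\frac1{16C_0A\sqrt n},\qquad \tilde G=G+\lambda\Lambda.
\]
The term $\lambda\Lambda$ is added because the measure constructed below might otherwise avoid the boxes of $\cR$. If $R$ and $R'$ are dyadic boxes of equal volume, then on $R$ the function $\ZI_{R'}$ is independent of one of the variables. Hence $\square\Lambda=0$ on each $R\in\cR$, and these boxes are $A$-regular for $\tilde G$.

Let $I_j(x)$ be the dyadic interval of length $2^{-j}$ containing $x$. With $I=I_j(x)$ define $\chi_j(x)=\ZI_{I^+}(x)-\ZI_{I^-}(x)$ and
\begin{equation}\label{fj}
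f_j(x,y,z)=\theta\Big(\frac1{|I^+|}\int_{I^+}\tilde G(\xi,y,z)\,d\xi-\frac1{|I^-|}\int_{I^-}\tilde G(\xi,y,z)\,d\xi\Big).
\end{equation}
Consider the Riesz product
\[
W=\prod_{j\in\cJ}(1+\beta_j\chi_j),\qquad \beta_j=\frac{f_j}{2\max(1,|f_j|)},
\]
and let $W_j$ be the product of its factors with index less than $j$.

As functions of $x$, both $\beta_j$ and $W_j$ are constant on dyadic intervals of length $2^{-j}$, since $b\ge2$. On these intervals $\chi_j$ has mean $0$ and $\chi_j^2$ has mean $1/2$. So $W>0$, $\int W=1$, and $W_j$ is the average of $W$ in $x$ over $I_j(x)$. Put
\[
\Sigma=\sum_{j\in\cJ}\int\min(f_j^2,|f_j|)\,W.
\]
Since $W-1=\sum_jW_j\beta_j\chi_j$, we have
\begin{equation}\label{gain}
\int\tilde GW-\int\tilde G=\frac1{4\theta}\sum_{j\in\cJ}\int\beta_jf_jW_j=\frac{\Sigma}{8\theta}.
\end{equation}
Since $\ln(1+s)\le s$, we also have
\begin{equation}\label{cost}
\int W\ln W\le\sum_{j\in\cJ}\int\beta_j\chi_j(1+\beta_j\chi_j)W_j=\frac12\sum_{j\in\cJ}\int\beta_j^2W\le\Sigma.
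\end{equation}

Now fix $x$. We apply Proposition \ref{P1} to the functions $f_j(x,\cdot,\cdot)$, $j\in\cJ$, listed in order of \emph{decreasing} $j$, and to the families
\[
\cQ_j(x)=\{Q:\ I_j(x)\times Q\in\cR\}
\]
of rectangles of area $2^{-(n-j)}$. By (R1) and the case $s=0$ of (R2), each $Q\in\cQ_j(x)$ is active for $f_j$. The earlier functions in the list are $f_{j+sb}$, $s\ge1$. By (R2) they satisfy $|\square f_{j+sb}|\le A\theta2^{-sb/4}$ on $Q$, so \eqref{tri} follows from \eqref{b}. The counting functions of the families $\cQ_j(x)$ add up to $\Lambda(x,\cdot,\cdot)$.

Take $w=W(x,\cdot,\cdot)/\omega(x)$ in \eqref{ent}, where $\omega(x)=\iint W\,dy\,dz$. Multiply by $\omega(x)$ and integrate in $x$. As $\int\omega\ln\omega\ge0$, relations \eqref{psi} and \eqref{cost} give
\[
\int\Lambda W\le C_0A^2n\Big(\int W\ln W+\Sigma\Big)\le2C_0A^2n\,\Sigma.
\]
By \eqref{gain} and the choice of $\lambda$, this means that
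\[
\int\tilde GW-\int\tilde G\ge\lambda\int\Lambda W.
\]
Substitute $\tilde G=G+\lambda\Lambda$. The terms $\lambda\int\Lambda W$ cancel, and we are left with
\[
2\|G\|_\infty\ge\int GW-\int G\ge\lambda\int\Lambda=\lambda\,2^{-n}\,\#\cR.
\]
The theorem is proved.

\section{Proof of Theorem \ref{T2}}

Average $G$ as at the beginning of the previous section. For all $0\le j\le n$ define $f_j$ by \eqref{fj} with $G$ in place of $\tilde G$. For each $x$ and $j$ apply Lemma \ref{L1} to $f_j(x,\cdot,\cdot)$ and $\cQ_j(x)$, with $r=0$ and $L=0$. Summing over $j$ and integrating in $x$, we get
\begin{equation}\label{l1}
2^{-n}\,\#\cR\lesssim A^2n\sum_{j=0}^n\int\min(f_j^2,1).
\end{equation}

Let $G_j$ be the average of $G$ in $x$ over $I_j(x)$. Put $d_j=G_{j+2}-G_j$ and $S=\big(\sum_j|G_{j+1}-G_j|^2\big)^{1/2}$. The function $f_j/\theta$ is the difference of the values of $d_j$ on two quarters of $I_j(x)$, and $\sum_jd_j^2\le4S^2$. Hence
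\[
\sum_{j=0}^n\int\min(f_j^2,1)\lesssim\sum_{j=0}^n\int\min(\theta^2d_j^2,1)\lesssim\int\min(\theta^2S^2,n).
\]
Burkholder's weak type inequality for the martingale square function \cite{Bur}, applied for each $(y,z)$, gives $t\,|\{S>t\}|\lesssim\|G\|_1$ for all $t>0$. Therefore
\[
\int\min(\theta^2S^2,n)=2\theta^2\int_0^{\sqrt n/\theta}t\,|\{S>t\}|\,dt\lesssim\theta\sqrt n\,\|G\|_1=\|G\|_1/A.
\]
Together with \eqref{l1} this proves the theorem.

\section{Proof of corollaries}

\begin{proof}[Proof of Corollary \ref{C1}]
Choose $n$ with $2N\le2^n<4N$. The dyadic boxes of volume $2^{-n}$ have $(n+1)(n+2)/2$ shapes, and at least half of the boxes of each shape contain no point of $P$. On such a box
\[
\square D_P=-N(x-x')(y-y')(z-z').
\]
This is at most $-1/32$ for the points in (R1), and at most $2^{-s-1}$ in modulus for the points in (R2). So every empty box is $16$-regular for $32D_P$. Apply Theorems \ref{T1} and \ref{T2} with $\#\cR\gtrsim n^22^n$.
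\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Let $|R|=2^{-n}$. Any other dyadic box $R'$ with $|R'|\ge|R|$ that meets $R$ has a side strictly longer than the corresponding side of $R$. Then $h_{R'}$ is independent of that variable on $R$, and so $\square H=\alpha_R\,\square h_R$ on $R$.

If $t\le|\alpha_R|<2t$, it follows that $R$ is $2$-regular for $H/(8t)$. Theorem \ref{T1} gives
\begin{equation}\label{level}
t\,2^{-n}\,\#\{R:\ |R|=2^{-n},\ t\le|\alpha_R|<2t\}\lesssim\sqrt n\,\|H\|_\infty.
\end{equation}
Applying this to $t,2t,4t,\dots$ we get \eqref{weak}, and hence \eqref{signed}.

For the last assertion note that $|\alpha_R|\le\|H\|_\infty$. The coefficients smaller than $n^{-3/2}\|H\|_\infty$ contribute $\lesssim\sqrt n\,\|H\|_\infty$. The others fall into $\lesssim\log n$ ranges of the form \eqref{level}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
By \cite{DKLL}, $-\ln\ZP(\|B\|_\infty\le\varepsilon)\lesssim\varepsilon^{-2}\log^5(1/\varepsilon)$. It remains to prove the reverse bound for small $\varepsilon$. As in \cite{Tal}, we first pass to one layer of the Haar expansion of white noise.

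Let $b$ be a large absolute integer, to be chosen below, and let $n$ be a multiple of $b$. Let $\cS$ be the family of dyadic boxes with sides $2^{-j_1},2^{-j_2},2^{-j_3}$, where $j_1+j_2+j_3=n$ and each $j_i$ is a multiple of $b$. Then $M=\#\cS\sim n^22^n$. Put $T_I(x)=2|I|^{-1}\int_0^xh_I$, which is the tent function of height $1$ on $I$, and let $T_R$ be the tensor product. Then
\[
B=2^{-n/2-3}Z+B',\qquad Z=\sum_{R\in\cS}g_RT_R,
\]
where the $g_R$ are independent standard Gaussian variables and $B'$ is independent of them. By Anderson's inequality \cite{And}, adding an independent term to a centered Gaussian vector does not increase the probability of a symmetric convex set. Thus
\begin{equation}\label{and}
\ZP(\|B\|_\infty\le\varepsilon)\le\ZP(\|Z\|_\infty\le2^{n/2+3}\varepsilon).
\end{equation}
Since $\ZP(1\le|g_R|\le2)>1/4$, Chernoff's bound shows that, outside an event of probability at most $2e^{-cM}$,
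\begin{equation}\label{typ}
\sum_{R\in\cS}g_R^2\le4M,\qquad\#\{R\in\cS:\ 1\le|g_R|\le2\}\ge M/5.
\end{equation}
We claim that \eqref{typ} implies $\|Z\|_\infty\gtrsim n^{3/2}$.

For $R\in\cS$ let $R^0$ be the product of the left halves of its sides. On $R^0$ the function $T_R$ is a product of three affine functions. For the box $R^0$ we therefore have $\square T_R\ge1/8$ at the points in (R1), and $|\square T_R|\le2^{-s}$ at the points in (R2).

Let $R'\in\cS$ have side exponents $j_i+\delta_i$, where $j_i$ are those of $R$. Then $\delta_1+\delta_2+\delta_3=0$. Put $|\delta|=\sum_i\max(\delta_i,0)$. At the points in (R2) for $R^0$,
\[
|\square T_{R'}|\le\min(1,2^{\delta_1-s})\min(1,2^{\delta_2})\min(1,2^{\delta_3})\le2^{-\max(s,|\delta|)}\le2^{-s/4}2^{-3|\delta|/4}.
\]
For given points and given $\delta$, at most $8$ boxes $R'$ have $\square T_{R'}\ne0$, and they all meet $R$. Let $g(R,\delta)$ be the largest $|g_{R'}|$ among the boxes of this shape that meet $R$, or $0$ if there are none. At the same points we get
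\[
|\square(Z-g_RT_R)|\le2^{-s/4}e_R,\qquad e_R=8\sum_{\delta\ne0}2^{-3|\delta|/4}g(R,\delta).
\]
For fixed $\delta$ each $R'$ meets at most $2^{|\delta|}$ of the corresponding boxes $R$. So $\sum_Rg(R,\delta)^2\le2^{|\delta|}\cdot4M$. Since $\delta\in b\mathbb Z^3$, Minkowski's inequality gives, for $b$ large enough,
\[
\Big(\sum_Re_R^2\Big)^{1/2}\le16\sqrt M\sum_{\delta\ne0}2^{-|\delta|/4}\le\frac{\sqrt M}{200}.
\]
Hence $e_R>1/16$ for fewer than $M/10$ boxes. By \eqref{typ}, at least $M/10$ boxes satisfy both $e_R\le1/16$ and $1\le|g_R|\le2$. For each of them $R^0$ is $33$-regular for $16Z$. Theorem \ref{T1}, applied to these boxes of volume $2^{-n-3}$, proves the claim.

By \eqref{and}, there is an absolute $c_1>0$ such that $\ZP(\|B\|_\infty\le\varepsilon)\le2e^{-cM}$ whenever $\varepsilon\le c_12^{-n/2}n^{3/2}$. Take the largest multiple $n$ of $b$ with this property. Then $n\sim\log(1/\varepsilon)$ and $2^n\sim\varepsilon^{-2}n^3$, so that $M\sim\varepsilon^{-2}\log^5(1/\varepsilon)$. This completes the proof.
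\end{proof}

\end{document}
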